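\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition*}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\osc}{osc}

\title{Discrepancy, Divergence, and a Strong Dichotomy\\ for Normal Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\emph{Korobov's problem} asks how quickly a real number $x$ can converge to normality in base $b$. In terms of the unnormalized discrepancy $\Delta_b(x,N)$ of the first $N$ points $b^nx \bmod 1$, two bounds are classical.

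(1) No $x$ has $\Delta_b(x,N)=o(\log N)$ (Schmidt, 1972).

(2) For each $b$, some $x$ has $\Delta_b(x,N)=O((\log N)^2)$ (Levin, 1999).

For one $x$ in all bases at once, the best published bound is $O(\sqrt N)$. We prove a \emph{strong dichotomy theorem} that locates a threshold between (1) and (2).

(1$'$) The numbers with $\Delta_b(x,N)=o((\log N)^{3/2})$ in even one base form a set of packing dimension $0$.

(2$'$) The numbers with $\Delta_b(x,N)\le(\log N)^{3/2+o(1)}$ in all bases simultaneously form a set of Hausdorff dimension $1$.

Thus, outside a set of dimension zero, the optimal exponent in Korobov's problem is exactly $3/2$, and absolute normality does not change it. The proof of (1$'$) measures the dependence between blocks of digits by Kullback--Leibler divergence. The proof of (2$'$) is a randomized feedback construction.
\end{abstract}

\section{Introduction}

A real number $x$ is \emph{normal} in base $b$ if the fractional parts $\{b^nx\}$ are uniformly distributed, and \emph{absolutely normal} if this holds for every integer $b\ge2$. Schnorr and Stimm \cite{SS} characterized normality by the failure of finite-state gamblers. Huang, Lutz, Mayordomo, and Stull \cite{HLMS} used the Kullback--Leibler divergence to quantify this characterization, showing that a sequence far from normal rewards a gambler and loses dimension. This paper shows that a sequence converging to normality \emph{too quickly} also rewards a gambler and loses dimension, and it determines how quickly is too quickly.

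Let $\Delta_b(x,N)$ be the largest error, up to time $N$, in the number of visits of $\{b^nx\}$ to an interval $[0,y)$. Almost every $x$ obeys a law of the iterated logarithm \cite{Phi}, so $\Delta_b(x,N)$ is typically about $\sqrt N$. In 1955 Korobov \cite{Kor} asked how small it can be. Schmidt's lower bound of order $\log N$ \cite{Sch} holds for all sequences, and Levin \cite{Lev} achieved $O((\log N)^2)$ in any one base. Hofer and Larcher \cite{HL} showed that Levin's binary number does no better. Bugeaud asked whether the optimal rate can be reached in all bases at once; see Aistleitner, Becher, Scheerer, and Slaman \cite{ABSS}, who obtained $O(\sqrt N)$ in all bases.

Our main theorem answers both questions, up to a power of $\log\log N$, outside a set of dimension zero. It says the following.
\begin{enumerate}
\item[1$'$.] For each $b$ and $\varepsilon>0$ there is a $c>0$ such that, for large $N$, at most $b^{\varepsilon N}$ strings of $N$ digits are compatible with $\Delta_b(x,N)\le c(\log N)^{3/2}$.
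\item[2$'$.] On a set of Hausdorff dimension $1$, the bound $\Delta_b(x,N)=O_b((\log N)^{3/2}(\log\log N)^{48})$ holds for every $b$.
\end{enumerate}
To our knowledge, 1$'$ is the first lower bound for Korobov's problem that goes beyond order $\log N$ outside a set of dimension zero. Statement 2$'$ improves Levin's exponent, and it does so with a single number in all bases. We do not decide whether an exceptional number, necessarily highly compressible, can beat the exponent $3/2$.

Several earlier ideas enter the proofs. The exponent is the one suggested by Talagrand's small ball estimate for the Brownian sheet \cite{Tal}. It also governs the planar case of Tusn\'ady's problem, recently settled by Wei \cite{Wei} with an oscillation potential; see \cite{Lei,Wen} for higher dimensions. Those papers concern colorings of point sets, whereas our points overlap in almost all their digits and have an arbitrary law of positive entropy. For 1$'$ we combine Schmidt's oscillation method \cite{Sch} with an entropy decrement argument in the manner of Tao \cite{Tao}, and with a summation of variances in the spirit of \cite{Hoc,KK}. For 2$'$ we use feedback on Haar-type coefficients, as in online thinning \cite{DFGR}. The feedback acts through a discrete form of the vine distributions of Joe \cite{Joe} and Bedford and Cooke \cite{BC}.

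\section{Divergence and discrepancy}

Logarithms are base 2 unless marked otherwise, and $\Sigma=\{0,\dots,b-1\}$.

\begin{definition*}
For $x\in[0,1)$, $b\ge 2$, and $N\ge1$, the \emph{discrepancy} of $x$ is
\[
\Delta_b(x,N)=\max_{t\le N}\ \sup_{0\le y\le1}\Big|\sum_{0\le n<t}\big(\one[\{b^nx\}<y]-y\big)\Big|.
\]
\end{definition*}
Within a factor of 2, this is $\max_{t\le N}tD_t$, where $D_t$ is the usual normalized discrepancy.

\subsection{Divergence from independence}

We write $H$ for entropy, $H_2$ for the binary entropy function, and $D$ for Kullback--Leibler divergence. We use the chain rule, Fano's inequality, and Pinsker's inequality $\|P-Q\|_1\le2\sqrt{D(P\|Q)}$; see \cite{CT}. The \emph{total correlation}
\[
\TC(Z^1,\dots,Z^n)=\sum_iH(Z^i)-H(Z^1,\dots,Z^n)
\]
is the divergence between the joint law and the product of its marginals. It does not increase when variables are grouped, or when each is replaced by a function of itself.

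\begin{definition*}
Fix a real $\theta$. For $q,m>0$, the \emph{spread} of a finitely supported random vector $Z\in\Z^d$ is
\[
\spr_{q,m}(Z)=\frac1d\sum_w\E\min\Big\{m,\ q^2\Big(1-\big|\E[e^{\mathrm i\theta Z_w/q}\mid Z_{<w}]\big|\Big)\Big\}.
\]
\end{definition*}

Spread is a truncated conditional variance. It is almost superadditive for almost independent summands.

\begin{lemma}\label{lem:spread}
We have $\spr_{2q,m}(Z)\ge\spr_{q,m}(Z)$ and
\[
\spr_{q,nm}\Big(\sum_{i=1}^nZ^i\Big)\ge\sum_{i=1}^n\spr_{q,m}(Z^i)-\frac{(nm)^2}{q^2}-2q^2\sqrt{\TC(Z^1,\dots,Z^n)/d}.
\]
\end{lemma}
\begin{proof}
Every characteristic function satisfies $1-|\varphi(2t)|\le4(1-|\varphi(t)|)$, because $1-\cos2v\le4(1-\cos v)$. This gives the first claim.

The function $\phi(z)=\min\{nm,q^2(1-|z|)\}$ is concave and $q^2$-Lipschitz. By concavity, the left side of the second claim does not increase if we condition on all the $Z^i_{<w}$. Let $P_w$ be the resulting conditional law of $(Z^i_w)_i$, and let $Q_w$ be the product of the laws of $Z^i_w$ given $Z^i_{<w}$. The chain rule gives $\sum_w\E D(P_w\|Q_w)=\TC$. By Pinsker's inequality, replacing $P_w$ by $Q_w$ costs at most $2q^2\sqrt{\TC/d}$.

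Under $Q_w$ the characteristic function is a product $\prod_iz_i$. Put $v_i=\min\{m/q^2,1-|z_i|\}$. Then $1-\prod_i|z_i|\ge\sum_iv_i-(\sum_iv_i)^2$ and $q^2\sum_iv_i\le nm$. Hence $\phi(\prod_iz_i)\ge q^2\sum_iv_i-(nm)^2/q^2$.
\end{proof}

\subsection{Tests}

Fix a real orthonormal basis of the mean-zero functions on $\Sigma$, with respect to the uniform probability measure.

\begin{definition*}
A \emph{test} of \emph{level} $j\ge2$ with \emph{interior} $u\in\Sigma^{j-2}$ is a function
\[
\alpha(x_1\cdots x_j)=\chi(x_1)\,\one[x_2\cdots x_{j-1}=u]\,\chi'(x_j),
\]
where $\chi,\chi'$ are basis functions. A test of level $1$ is a function $\chi(x_1)$; its interior is empty, and we put $\chi'=\chi$.
\end{definition*}

A test is bounded by $b$ and has squared norm $b^{-|u|}$. The tests placed on an interval of positions form an orthogonal basis of the functions of those positions that have mean zero in each end symbol. Tests on different intervals are orthogonal.

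\begin{lemma}\label{lem:expand}
Let $y=0.y_0\cdots y_{k-1}$ in base $b$, and let $g(x)=\one[0.x_0\cdots x_{k-1}<y]-y$. Then
\[
g(x)=\sum_{s<k}b^{-s}G_s(x_s\cdots x_{k-1}),
\]
where $G_s$ is a combination, with coefficients $O_b(1)$, of tests starting at $x_s$ whose interiors are prefixes of $y_{s+1}y_{s+2}\cdots$. For each $j$, the part of $G_s$ with levels greater than $j$ is $O_b(1)$, and it vanishes unless $x_i=y_i$ for $s<i<s+j$.
\end{lemma}
\begin{proof}
Let $g_{s,t}$ be the conditional expectation of $g$ given $x_s,\dots,x_t$, with $g_{s,t}=0$ for $s>t$. Then
\[
g_{s,k-1}=b^{-s}\big(\one[0.x_s\cdots x_{k-1}<\{b^sy\}]-\{b^sy\}\big).
\]
Hence $|g_{s,t}|\le b^{-s}$, and $g_{s,t}=g_{s,k-1}$ unless $x$ and $y$ agree on $[s,t]$. The function $g_{s,t}-g_{s,t-1}-g_{s+1,t}+g_{s+1,t-1}$ has mean zero in $x_s$ and in $x_t$, and it vanishes unless $x$ and $y$ agree on $(s,t)$. Let $b^{-s}G_s$ be its sum over $s\le t<k$. All the claims follow by telescoping.
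\end{proof}

\section{Strong Dichotomy}

\begin{theorem}[strong dichotomy for discrepancy]\label{thm:main}\
\begin{enumerate}
\item For every $b\ge2$ and $\varepsilon>0$ there is a $c>0$ such that, for all large $N$, the set
\[
\{x\in[0,1):\Delta_b(x,N)\le c(\log N)^{3/2}\}
\]
meets at most $b^{\varepsilon N}$ of the $b$-adic intervals of length $b^{-N}$.
\item There is a probability measure $\nu$ on $[0,1)$, with $\nu(I)\le|I|^{1-o(1)}$ uniformly for intervals $I$ as $|I|\to0$, such that for $\nu$-almost every $x$ and every integer $b\ge2$,
\[
\Delta_b(x,N)=O_b\big((\log N)^{3/2}(\log\log N)^{48}\big).
\]
\end{enumerate}
\end{theorem}

\subsection{Proof of the first part}

Suppose that $\{x:\Delta_b(x,N)\le\Delta_0\}$ meets more than $b^{\varepsilon N}$ intervals. Put $k=\lfloor\log_bN\rfloor$ and $\Delta=4\Delta_0+2k+2b$. It suffices to show that $\Delta=\Omega_{b,\varepsilon}(k^{3/2})$, so assume that $\Delta\le k^{3/2}$. In this proof the constants in $O(\cdot)$ depend only on $b$.

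For an $N$-periodic $X\in\Sigma^{\Z}$, let $z_n=0.X_n\cdots X_{n+k-1}$. Define $F(t,y)$ for $t\in\Z$ and $y\in[0,1)$ by
\[
F(0,y)=0,\qquad F(t+1,y)-F(t,y)=\one[z_t<y]-y,
\]
and extend it with period 1 in $y$. Call $X$ \emph{balanced} if $|F(t,y)-F(t',y)|\le\Delta$ for all $y$ whenever $|t-t'|\le N$. If $\Delta_b(x,N)\le\Delta_0$, then repeating the first $N$ digits of $x$ gives a balanced sequence. Indeed, a time interval meets at most two periods, and each contributes at most $2\Delta_0$, plus $k$ for wrapping around and $b$ for truncation.

Let $X$ be a uniformly random balanced sequence. It is stationary, so its entropy per symbol is nonincreasing in the block length. Thus the numbers
\[
h_i=b^{-i}H(X_0\cdots X_{b^i-1})\qquad(0\le i\le k)
\]
are nonincreasing and lie in $[\varepsilon,\log b]$. Cut an interval of length $b^{i'}$ into blocks of length $b^i$, where $i\ge k/3$. The points $z_n$ of a block depend on at most $b^i+k$ digits, so the lists of points of the blocks satisfy
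\begin{equation}\label{eq:tc}
\TC\le b^{i'}(h_i-h_{i'}+b^{-k/4}).
\end{equation}

For $I=[t,t')$, let $M_I(y)$ and $\osc_I(y)$ be the maximum and the oscillation of $F(n,y)$ over $t\le n\le t'$. The numbers $o_i=\E\int_0^1\osc_{[0,b^i)}(y)\,dy$ are nondecreasing and lie in $[0,\Delta]$. For $J\subseteq I$ we have $0\le M_I-M_J\le\osc_I-\osc_J$. Hence, if $J,J'$ have length $b^i$ and lie in an interval of length $b^{i'}$, then
\begin{equation}\label{eq:osc}
\E\int_0^1|M_{J'}-M_J|\,dy\le2(o_{i'}-o_i).
\end{equation}
At a typical scale, $o_i$ grows by $O(\Delta/k)$. We will show that it must grow by $\Omega_{b,\varepsilon}(\sqrt k)$.

\paragraph{Step 1: choosing a scale.}
Let $\delta\in(0,1)$ be a constant to be fixed later, and put
\[
G=\lceil(\log k)^2\rceil,\quad u_1=\lceil\tfrac34\log_bk\rceil,\quad u_2=\lfloor\log_b(\delta k)\rfloor,\quad i(j)=G(\lfloor j/G\rfloor-1).
\]
For a position $n$ in a block of length $b^i$, let $m_j(n)$ count the positions of that block at which the word $X_n\cdots X_{n+j-1}$ starts. Call $n$ a \emph{$j$-minority} if $m_{j+1}(n)\le m_j(n)/2$. Since $m_i(n)\le1+2\Delta$, this happens for only $O(\log k)$ values $j\ge i$.

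There is a $j\in[k/2,3k/4]$ with the following properties.
\begin{enumerate}
\item[(a)] In a block of length $b^{i(j)}$, the expected fraction of $j$-minorities is $O((\log k)/G)$.
\item[(b)] $h_{i(j)}-h_{j+u_1}=O(G/k)$.
\item[(c)] $\sum_{u_1<u\le u_2+2}b^{(u-u_2)/4}\sqrt{k(h_{j+u-1}-h_{j+u})}=O(1)$.
\item[(d)] $o_{j+u_1+2}-o_j=O(G\Delta/k)$.
\item[(e)] $o_{j+u_2+2}-o_{j+u_2}=O(\Delta/k)$.
\end{enumerate}
Each bound holds on average over $j$: (a) by the preceding paragraph, and the others by telescoping, with Cauchy--Schwarz for (c). Markov's inequality gives a common $j$. Fix it, and let \emph{block} mean a block of length $b^{i(j)}$.

\paragraph{Step 2: few points are crowded.}
Put $\mu=b^{u_1}$ and $I=[0,\mu b^j)$. Call $n\in I$ \emph{crowded} if its word of length $j$ starts at more than $8\mu$ positions of $I$. Let $J,J'$ be the intervals of length $b^j$ just before and just after $I$, and let $R=M_{J'}-M_J$. The function $F(t,y+2b^{-j})-F(t,y)$ decreases by at most $2b^{-j}$ per time step. Therefore
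\[
R(y+2b^{-j})-R(y)\ge\#\{n\in I:z_n\in[y,y+2b^{-j})\bmod1\}-2\mu-4.
\]
A word that starts $m>8\mu$ times makes the right side at least $m/2$ on its own $y$-interval of length $b^{-j}$. By \eqref{eq:osc} and (d), the expected fraction of crowded positions is $O(G\Delta/(k\mu))=o(1)$.

\paragraph{Step 3: counts retain entropy.}
Let $s\ge2$ be a large integer depending on $b$ and $\varepsilon$. Put $d=b^{j+s}$ and $n_u=b^{u+s}$. Fix $y_0\in[0,1/d)$ and let $y_w=y_0+w/d$. For a set $S$ of positions, let $Z^S\in\Z^d$ count the points $z_n$, $n\in S$, in the cells $[y_w,y_{w+1})\bmod1$.

Divide the blocks of $I$ at random into $n_{u_1}$ equal groups $S$, each with $b^{j-s}$ positions. If $n$ is not crowded, its word of length $j$ starts in another block of its group with probability at most $8\mu/n_{u_1}=8b^{-s}$. We can therefore fix a grouping in which the positions that have such a repetition or are $j$-minorities make up an expected fraction $p\le8b^{-s}+o(1)$.

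Let $Y^S$ count the words of length $j+1$ that start in $S$. Given $Y^S$ and $X_n\cdots X_{n+j-1}$, guess that $X_{n+j}$ is the most frequent continuation. The guess is correct outside the positions just described. Describing the first $j$ digits of each block directly and applying Fano's inequality to the rest, we get, on average over $S$,
\[
H(X_S\mid Y^S)\le|S|\big(H_2(p)+p\log b+o(1)\big).
\]
To recover $Y^S$ from $Z^S$, it suffices to split the count of each cell that contains a multiple of $b^{-j-1}$. Such a cell costs at most $\log(1+Z^S_w)\le Z^S_w$ bits. By stationarity, a point lies in a given cell with probability at most $1/d+2\Delta/N$. Hence $H(Y^S\mid Z^S)\le|S|(b^{1-s}+o(1))$. Since $\sum_SH(X_S)\ge\varepsilon|I|$, a large $s$ makes $H(Z^S)\ge\varepsilon|S|/2$ on average.

Now choose $S$ and $w$ uniformly. The variable $Z^S_w$ has mean at most 1, and its entropy given $(S,w,Z^S_{<w})$ is at least $\varepsilon b^{-2s}/2$. Let $p'$ be the probability that it differs from its conditional mode. A nonnegative integer variable of mean $m$ has entropy at most $\log(e(1+m))$. The conditional entropy is therefore at most $H_2(p')+p'\log(e(1+1/p'))$, which forces $p'\ge2c_0$ for some $c_0=c_0(b,\varepsilon)>0$.

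By Parseval's identity, a law $P$ on $\Z$ with characteristic function $\varphi$ satisfies
\[
\frac1{2\pi}\int_0^{2\pi}(1-|\varphi|)\ge\frac12\Big(1-\sum_nP(n)^2\Big)\ge\frac12(1-\max P).
\]
We can thus fix $\theta\in[0,2\pi]$ so that the average of $\spr_{1,1}(Z^S)$ is at least $c_0$.

\paragraph{Step 4: adding spreads.}
Let $A\ge1$ be a constant. For $u_1\le u\le u_2$, let $q_u$ be the least power of 2 with $q_u^2\ge An_ub^{(u_2-u)/4}$, and put
\[
\psi_u=n_u^{-1}\spr_{q_u,n_u}\big(Z^{[0,b^{j+u})}\big).
\]
Apply Lemma~\ref{lem:spread} to the groups. By \eqref{eq:tc} and (b), they have $\TC/d=O(Gk^{-1/4})$, so
\[
\psi_{u_1}\ge c_0-A^{-1}-O(Ak^{1/16}\cdot G^{1/2}k^{-1/8})=c_0-A^{-1}-o(1).
\]
For $u>u_1$, apply it to $b$ consecutive intervals of length $b^{j+u-1}$. Since $b^u\le\delta kb^{u-u_2}$, stationarity and \eqref{eq:tc} give
\[
\psi_u\ge\psi_{u-1}-b^{(u-u_2)/4}\Big(A^{-1}+8A\sqrt{\delta k(h_{j+u-1}-h_{j+u}+b^{-k/4})}\Big).
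\]
By (c), then, $\psi_{u_2}\ge c_0-O(1/A)-O(A\sqrt\delta)-o(1)$.

\paragraph{Step 5: spread forces oscillation.}
Take consecutive intervals $I_1,I_2,I_3$ of length $b^{j+u_2}$. Let $Z=Z^{I_2}$ and $q=q_{u_2}$, and let $W$ list the points of $I_1$ and $I_3$. By \eqref{eq:tc} and (c), the mutual information of $Z$ and $W$ is $O(\delta d)$. The chain rule and Pinsker's inequality give
\[
\frac1d\sum_w\E\Big(1-\big|\E[e^{\mathrm i\theta Z_w/q}\mid Z_{<w},W]\big|\Big)\ge\frac{\psi_{u_2}}{4A}-O(\sqrt\delta)\ge\frac{c_0}{8A},
\]
provided that we choose first $A$ large and then $\delta$ small.

Let $R=M_{I_3}-M_{I_1}$. Then $R(y_{w+1})-R(y_w)$ is $Z_w$ plus a function of $W$. Since $|e^{\mathrm iv}-1|\le|v|$, it follows that
\[
\frac1d\sum_w\E|R(y_{w+1})-R(y_w)|\ge\frac{c_0q}{16\pi A}=\Omega_{b,\varepsilon}(\sqrt k),
\]
uniformly in $y_0$. The average of the left side over $y_0$ is at most $2\E\int|R|$, which is $O(\Delta/k)$ by \eqref{eq:osc} and (e). This proves the first part. \qed

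\subsection{Tilted blocks}

The second part will follow from a finite statement.

\begin{proposition}\label{prop:stage}
Let $B\ge2$, and let $k$ be a sufficiently large power of $2$. Let $\ell$ be the least multiple of $B!$ with $\ell\ge(\log k)^2$, and put $\Lambda=k\ell^3$. Every binary string, of any length $q_0$, has a random extension by $(2^k+2)\Lambda$ bits with these properties.
\begin{enumerate}
\item Each value of the first $n$ new bits has probability at most $2^{-n+4n/\ell^3}$.
\item With probability at least $1/2$, every $x$ whose expansion begins with the extended string satisfies
\[
\Big|\sum_{n\in I}\big(\one[\{b^nx\}<y]-y\big)\Big|\le k^{3/2}\ell^{24}
\]
for all $2\le b\le B$, all $y\in[0,1]$, and all intervals $I$ of integers $n$ with $q_0\le n\log b<q_0+(2^k+2)\Lambda$.
\end{enumerate}
\end{proposition}

The plan is to record the random error of each test and to cancel it later by tilting the law of the digits. A long word feels about $k^2$ tilts at once, so its probability can be far from uniform at any one time. We arrange that this probability is multilinear in the recorded errors, which are martingales. It is then very nearly uniform on average over time.

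Until the proposition is proved, constants may depend on $B$. A quantity is \emph{negligible} if it is at most $e^{-\Omega(\ell)}$ in absolute value; this property survives multiplication by $k^{O(1)}$. An event is \emph{overwhelming} if it fails with probability $e^{-\Omega(k\ell)}$; this property survives $e^{O(k)}$ intersections. Let $\cB$ be the set of integers in $[2,B]$ that are not perfect powers. We use the tests of level at most $k$ in the bases $b\in\cB$, and we put $\gamma=k^{-1/2}\ell^{-2}$.

The \emph{scale} of a level $j$ is the power $J$ of 2 with $J\le j<2J$. A test is \emph{periodic} if $J\ge40\ell$ and its interior has a period at most $J/20$. A \emph{family} $\cA$ consists of all tests with a given base, a given scale $J$, a given residue $j_0$ of the level modulo $\ell$, and given $\chi,\chi'$, restricted either to the periodic tests or to the nonperiodic ones. There are $O(\ell\log k)$ families. Put
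\[
m_J=8\ell\lceil J/\ell\rceil,\qquad n_J=\max\{1,\lfloor J/(20\ell)\rfloor\},\qquad K_J=\lceil k/m_J\rceil,
\]
so that $n_JK_J=\Omega(k/\ell)$.

A \emph{block} now has positions $1,\dots,m_J$. An interval in it is \emph{active} if it starts at one of $2\ell,3\ell,\dots,(n_J+1)\ell$ and its length is a level of $\cA$. A word $x$ \emph{activates} $\alpha\in\cA$ on an active interval $I$ if $\alpha$ has level $|I|$ and $x$ shows the interior of $\alpha$ between the ends of $I$. All densities are relative to the uniform law.

\begin{lemma}\label{lem:tilt}
For each family $\cA$ there are probability densities $f$ on $\Sigma^{m_J}$, indexed by signs $\sigma\in\{-1,1\}^{\cA}$, whose marginals $f_I$ on intervals have the following properties.
\begin{enumerate}
\item[(i)] Adding a position to $I$ multiplies $f_I$ by $1+O(1/\ell)$.
\item[(ii)] The value $f_I(x)$ depends only on the signs of tests that $x$ activates within $I$. Its mean under uniform signs is $1$.
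\item[(iii)] The function $f_I$ ignores its first symbol unless $\min I\equiv0$, and its last symbol unless $\max I\equiv j_0-1\pmod\ell$. Also, $f$ ignores the first and last $\ell-1$ symbols of the block.
\item[(iv)] On words that activate $\alpha$ on $I$,
\[
f_I=f_I^-+\gamma\sigma_\alpha f_I^+\alpha .
\]
Here $f_I^\pm$ are nonnegative, are $O(f_I)$, and depend only on activated signs of level at most $|I|-\ell$. The function $f_I^+$ ignores the end symbols. Under uniform signs, $f_I^-$ has mean $1$ and $f_I^+$ has mean at least $1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Nonperiodic families.} We define the marginals by induction on length. Write $L_{s,t}=f_{[s,t]}/f_{[s+1,t]}$ and $R_{s,t}=f_{[s,t]}/f_{[s,t-1]}$, with $f=L=R=1$ for empty intervals. Let $A_{s,t}=1$ if $|L_{s,t-1}-1|\le1/\ell$ for every value of $x_s$ and $|R_{s+1,t}-1|\le1/\ell$ for every value of $x_t$; otherwise let $A_{s,t}=0$. Put $g_{s,t}=\gamma\sigma_\alpha A_{s,t}\alpha$ if $x$ activates $\alpha$ on $[s,t]$, and $g_{s,t}=0$ otherwise. Define
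\[
f_{[s,t]}=f_{[s+1,t-1]}\,(L_{s,t-1}R_{s+1,t}+g_{s,t}).
\]
These marginals are consistent because $g_{s,t}$ has mean zero in each end symbol. Moreover,
\begin{equation}\label{eq:vine}
L_{s,t}=L_{s,t-1}+g_{s,t}/R_{s+1,t},\qquad R_{s,t}=R_{s+1,t}+g_{s,t}/L_{s,t-1}.
\end{equation}
By induction all these ratios lie within $2/\ell$ of 1, which gives positivity and (i). Property (iii) follows from \eqref{eq:vine}, and the dependence claim in (ii) follows by induction.

A word cannot activate the same test twice. Otherwise $n_J\ge2$, so $J\ge40\ell$, and the interior would have a period at most $J/20$. For a fixed word, then, different intervals use different signs. Suppose that we delete all $g_{s,t}$ of length greater than $j$. For $|I|\ge j$, the marginal $f_I$ becomes the product of the marginals of length $j$ within $I$, divided by marginals of length $j-1$. Each factor of length $j$ is affine in its own sign, so averaging these signs deletes the $g_{s,t}$ of length $j$ as well. Descending in $j$ proves (ii).

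For (iv), take $f^-_{[s,t]}=f_{[s+1,t-1]}L_{s,t-1}R_{s+1,t}$ and $f^+_{[s,t]}=f_{[s+1,t-1]}A_{s,t}$. Only the mean of $f^+$ remains to be checked. Fix the word and the signs of the intervals starting after $s$; this fixes $f_{[s+1,t-1]}$. By \eqref{eq:vine}, for each $x_s$ the sequence $L_{s,s-1},\dots,L_{s,t-1}$ is a martingale with increments $O(\gamma)$. By Chebyshev's inequality, the first condition for $A_{s,t}=1$ fails with conditional probability $O(k\gamma^2\ell^2)=O(\ell^{-2})$. The second condition is symmetric. Hence $f^+$ has mean $1-O(\ell^{-2})$.

\emph{Periodic families.} Place $\alpha$ on an active interval $[s,t]$ of its level, and extend its interior, with its least period, to a two-sided sequence $v$. Put
\[
\psi_L=1-\one[x_i=v_i\text{ for }s-\ell<i<s]\cdot\frac{b\,\one[x_{s-\ell}=v_{s-\ell}]-1}{b-1},
\]
and define $\psi_R$ symmetrically on $(t,t+\ell]$. Let $f=1+\gamma\sum\sigma_\alpha\,\alpha\,\psi_L\psi_R$, summed over all placements.

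The interiors of two activated placements overlap in more than $J/2$ positions. The Fine--Wilf theorem says that a word of length at least $p+p'$ with periods $p,p'$ has period $\gcd(p,p')$, so the two placements have the same extension $v$. If their left ends differ by at least $2\ell$, the one that starts later therefore has $\psi_L=0$. Right ends behave symmetrically. Thus at most four terms are nonzero, so $f=1+O(\gamma)$, which gives (i).

Each product $\alpha\psi_L\psi_R$ is a sum of four functions, on the intervals $[s,t]$, $[s-\ell,t]$, $[s,t+\ell]$, and $[s-\ell,t+\ell]$. Each has mean zero in each of its end symbols, and the first is $\alpha$. The marginal $f_I$ keeps exactly the summands whose intervals lie in $I$. This gives (ii)--(iv), with $f_I^+=1$.
\end{proof}

For $\alpha\in\cA$ with interior $u$, let $\kappa_\alpha$ be $\gamma b^{-|u|}$ times the sum of the means of $f_I^+$ over the active intervals of its level. Then $\kappa_\alpha\ge\gamma n_Jb^{-|u|}/2$.

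We will use $K_J$ independent blocks in a row, each with its own signs, surrounded by uniform digits. Properties (i)--(iv) carry over to intervals of this longer word. If the signs are independent, and the sign of $\alpha$ in block $c$ has mean $a_{\alpha,c}$, we write $\Psi(a)$ for the expectation of a function $\Psi$ of the signs. We write $f^a$ for the expected density.

\subsection{The construction}

The base-$b$ digit $x_n=\lfloor b\{b^nx\}\rfloor$ has \emph{location} $n\log b$. For $0\le\tau<2^k$, \emph{round} $\tau$ consists of the locations in $[P_\tau,P_\tau+\Lambda)$, where $P_\tau=q_0+(\tau+1)\Lambda$. Each round is cut into $\ell^3$ \emph{segments} of length $k$. A \emph{source} is a triple $(b,p,\rho)$ consisting of a base $b\in\cB$, a segment number $p$, and a residue $\rho$ modulo $\ell$.

The rounds cycle through $Q=\ell^6$ \emph{types}. There is one \emph{replay} type for each source and each family in its base, and one \emph{linear} type for each pair $(b,\rho)$. The remaining types are idle.

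A round that is not idle has a \emph{window} of $O(k)$ base-$b$ digits $x_{n+1},x_{n+2},\dots$, where $n\equiv\rho\pmod\ell$ and $n\log b=P_\tau+\Lambda/2+O(k\ell^2)$. It also has a density on this window, specified below. The density is at most $2^{k-1}$ and is determined by the bits before round $\tau-1$. We read the window from $x$ truncated at bit $P_\tau+3\Lambda/4$. Given the earlier bits, we draw the bits in $[P_\tau+\Lambda/4,P_\tau+3\Lambda/4)$ with probability proportional to the density of the window. All other new bits are uniform.

In the \emph{model law} of a round, the window has exactly the specified density and the other digits of its base are independent and uniform. In every other base, and in idle rounds, the model law is uniform.

In each round, a source reads the first $2k$ digits of its base from the start of its segment. It reads them from $x$ truncated $k\ell^2$ bits after that start. Let $\cF_\tau$ be generated by this truncation, with the same formula for $\tau=-1$. Each source thus has its own filtration.

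\begin{lemma}\label{lem:indep}
The windows can be placed in advance so that, for every source and round, the law of the digits read, given $\cF_{\tau-1}$, is within $e^{-k\ell}$ of their model law in total variation. With overwhelming probability, all digits read are true digits of every $x$ with the constructed prefix.
\end{lemma}
\begin{proof}
Let the window have base $b$. Call $n$ \emph{bad} for $b'\in\cB\setminus\{b\}$ if
\[
|hb^{n+1}+h'b'^{\,n'}|\le b^n2^{-\Lambda/8}
\]
for some $n'\ge0$ and integers $0<|h|,|h'|\le4^{k\ell}$. Take $B+1$ candidates for $n$, spaced $k\ell^2$ apart, just after the middle of the round. Suppose that two candidates $n<\tilde n$ are bad for the same $b'$. Dividing the two relations gives
\[
\frac{\tilde hh'}{h\tilde h'}\,b^{\tilde n-n}\,b'^{\,n'-\tilde n'}=1+O(2^{-\Lambda/8}).
\]
Hence $|n'-\tilde n'|=O(k\ell^2)$. The left side then has denominator $2^{O(k\ell^2)}$, so it equals 1. The vectors of prime exponents of $b$ and $b'$ are linearly independent, so $\tilde n-n=O(k\ell)$, a contradiction. We can therefore choose a candidate that is bad for no $b'$.

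Consider a source of base $b'$ whose first digit has index $n'$. Condition on the first $q$ bits, where $q$ is the larger of $P_\tau-\Lambda/4$ and the truncation point of $\cF_{\tau-1}$. The segment starts at least $\Lambda/4$ after $q$, and $q\le P_\tau+k\ell^2$. Suppose for the moment that all later bits are uniform.

If $b'=b$ or the round is idle, all the digits concerned are jointly uniform up to an error $O(2^{-\Lambda/4})$. Otherwise, every frequency $hb^{n+1}+h'b'^{\,n'}$ with $(h,h')\ne0$ and $|h|,|h'|\le4^{k\ell}$ has absolute value at least $2^{q+\Lambda/4}$. The corresponding Fourier coefficients of $(\{b^{n+1}x\},\{b'^{\,n'}x\})$ are thus at most $2^{-\Lambda/4}$.

By the Erd\H os--Tur\'an--Koksma inequality \cite{DT}, a law on $[0,1)^2$ whose nonzero Fourier coefficients up to height $M$ are at most $\eta$ gives each rectangle its area up to $O(1/M+M^2\eta)$. The digits concerned define $e^{O(k)}$ rectangles, so they are jointly uniform up to $e^{O(k)}4^{-k\ell}$. A truncation fails to determine the digits read from it only if its dyadic interval contains a point of the corresponding $b$-adic or $b'$-adic grid. This has probability $2^{-k\ell^2+O(k)}$.

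The same estimates show that the normalizing constant of the round is $1+O(3^{-k\ell})$. Multiplying by the density of the window proves both claims.
\end{proof}

Each round multiplies probabilities by at most $2^k$, and it begins with $\Lambda/4$ uniform bits. This proves property 1 of Proposition~\ref{prop:stage}.

We write $\E'$ for expectation given $\cF_{\tau-1}$, for the source under discussion. We estimate it using the model law. The variables concerned are $e^{O(k)}$ and there are $2^k$ rounds, so the resulting errors total $e^{-\Omega(k\ell)}$, and we omit them.

\paragraph{Noise and load.}
Put
\[
\lambda=k^{-1/2}\ell^{-16},\qquad \Theta=k^{1/2}\ell^{20},\qquad U_j=\ell^{30}b^j,\qquad T_j=K_JU_j .
\]
Fix a source $(b,p,\rho)$ and a test $\alpha$ of level $j$ with interior $u$. Let $V_{p,\alpha}(\tau)$ be the sum of $\alpha(x_n\cdots x_{n+j-1})$ over the indices $n\equiv\rho\pmod\ell$ located in segment $p$ of round $\tau$. Let $Y_{p,\alpha}(\tau)$ count the \emph{hits}, that is, those $n$ at which the interior is $u$. We drop subscripts when no confusion can arise. The \emph{noise} is $\xi=V-\E'V$. For any variable $V$, put
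\[
r(V)=\E'\cosh\big(\lambda(V-\E'V)\big)-1\le\E'\cosh(2\lambda V)-1.
\]
The \emph{load} of $\alpha$ in the round is $r(V)+\lambda^2\E'Y$.

\paragraph{Replay rounds.}
For each level $j$, divide the rounds into consecutive \emph{periods} of length $T_j$, and divide each period into $K_J$ \emph{parts} of length $U_j$. Within a part, define the \emph{recorded noise}
\[
\xi'=\xi\one[|\xi|\le\Theta]-\E'\big(\xi\one[|\xi|\le\Theta]\big).
\]
Stop recording, and set $\xi'=0$ for the rest of the part, as soon as the sum of the earlier $\xi'$ in the part exceeds $\Theta$ in absolute value, or the total load of the part through the current round exceeds 1. This rule is predictable, so the partial sums of $\xi'$ form a martingale bounded by $3\Theta$.

A replay round for this source and a family $\cA$ uses the density $f^a$. For $\alpha\in\cA$ of level $j$, if the round lies in period $e+2$ of that level, we put
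\[
a_{\alpha,c}=-\frac{Q}{\kappa_\alpha T_j}\sum_{\tau\in\text{part $c$ of period $e$}}\xi'_{p,\alpha}(\tau).
\]
In the first two periods we put $a_{\alpha,c}=0$. Since $\kappa_\alpha T_j/Q=\Omega(\ell\Theta)$, these means are $O(1/\ell)$.

\paragraph{Linear rounds.}
A linear round for $(b,\rho)$ uses the density $1+\sum_\alpha\zeta_\alpha\alpha$, with all tests starting at position $\ell$ of the window and $|\zeta_\alpha|\le k^{-2}$. This density is $1+O(1/k)$.

Fix $(b,\rho)$. The \emph{intended drift} of $\alpha$ is $\kappa_\alpha\sum_ca_{\alpha,c}$ in a replay round for a source $(b,p,\rho)$ and the family of $\alpha$. It is $\zeta_\alpha b^{-|u|}$ in a linear round for $(b,\rho)$, and it is 0 in all other rounds. The \emph{bias} $\beta_\alpha(\tau)$ is $\sum_p\E'V_{p,\alpha}(\tau)$ minus the intended drift.

An \emph{epoch} of level $j$ consists of $k^5$ periods. In epoch $e+2$ we use
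\[
\zeta_\alpha=-\frac{Qb^{|u|}}{k^5T_j}\sum_{\tau\in\text{epoch }e}\Big(\beta_\alpha(\tau)+\sum_p(\xi_{p,\alpha}-\xi'_{p,\alpha})(\tau)\Big),
\]
clipped to $[-k^{-2},k^{-2}]$. In the first two epochs we use $\zeta_\alpha=0$. This completes the construction.

\subsection{Averaging the tilts}

We first note that repeated hits are rare. Take at most $k$ tests of one level, with distinct interiors of length at least $\ell/2$, and let $Y$ be their total number of hits for one source in one round. Under the model law, each digit has conditional probability at most $0.6$ given the earlier ones. Each further hit ends at least $\ell$ places after the previous one and prescribes at least $\ell/2$ new digits. Hence $\E'Y$ is negligible, and
\begin{equation}\label{eq:hits}
\E'\one[Y\ge m]\le e^{-\Omega(\ell)(m-1)}\,\E'Y\qquad(m\ge1).
\end{equation}
In particular,
\begin{equation}\label{eq:long}
|V|=O(Y)\quad\text{implies}\quad r(V)=O(\lambda^2\E'Y).
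\end{equation}

For a replay round $t$, let $a_t$ be its vector of means. Let $a_t(\tau)$ be the same vector computed only from the noise recorded up to round $\tau$. Its entries of level $j$ change only when $T_j<t-\tau\le3T_j$. Levels in a family differ by at least $\ell$, and $T_j/T_i\ge b^{j-i}/k$ for $j\ge i$. So the levels change during disjoint time intervals, from highest to lowest. Within one level, different blocks change during different parts.

\begin{lemma}\label{lem:mart}
Fix a replay round $t$ and a word $x$ in its window. There are predictable $\epsilon_\tau\ge0$, with negligible sum, such that every nonnegative function $\Psi$ of the signs activated by $x$ satisfies
\[
\big|\E'\Psi(a_t(\tau))-\Psi(a_t(\tau-1))\big|\le\epsilon_\tau\Psi(a_t(\tau-1)).
\]
\end{lemma}
\begin{proof}
It suffices to treat the indicator of one sign pattern. In round $\tau$ its probability is multiplied by $\prod_\alpha(1+\delta_\alpha)$. The product runs over the at most $k$ activated tests, all of one level and one block, whose noise is being recorded. Each $\delta_\alpha$ is a predictable multiple of $\xi'_\alpha$, so $\E'\delta_\alpha=0$. If there is at most one factor, we are done.

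Otherwise $J\ge40\ell$, so \eqref{eq:hits} applies to $Y=\sum_\alpha Y_\alpha$. Put $h=\E'Y$. Always $|\delta_\alpha|\le1$. If $\alpha$ is not hit, then $|\xi'_\alpha|\le3b\E'Y_\alpha$, and so $|\delta_\alpha|\le\E'Y_\alpha$. Therefore $|\prod(1+\delta_\alpha)-1-\sum\delta_\alpha|$ is $O(h(Y+h))$ when $Y\le1$, and it is $O(2^Y)$ in any case. By \eqref{eq:hits}, its expectation is $h$ times a negligible factor. The stopping rule bounds the sum of $h$ over all rounds by $k^3\lambda^{-2}$.
\end{proof}

\begin{lemma}\label{lem:avg}
Fix a replay type. Each of the following holds with overwhelming probability, uniformly in the fixed data.
\begin{enumerate}
\item Let $\Psi\ge0$ depend only on signs of level at most $j-\ell$ activated by a word $x$, and suppose that $\Psi=O(f_I(x))$ for some $|I|\le j$. Let $\cT$ be a set of rounds of this type within an interval of length $T_j$. Then $T_j^{-1}\sum_{t\in\cT}(\Psi(a_t)-\Psi(0))$ is negligible.
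\item Let $J\ge40\ell$, let $t$ be a round of this type, and let $\Phi$ be a function of one block with values in $[0,1]$. Then $\int\Phi f^{a_t}\le2\int\Phi+b^{-J/4}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, let $a_t^i$ be $a_t$ with the entries of level less than $i$ set to zero, and put $S_i=\sum_{t\in\cT}\Psi(a_t^i)$. Under $a_t^i$, marginals of length less than $i$ are uniform by (ii). Hence (i) gives $\Psi(a_t^i)=O(1.1^{j-i})$.

Fix a level $i\le j-\ell$ of the family, and split $S_i$ according to the periods of level $i$. For $t$ in period $e$, the vector $a_t(\cdot)$ equals $a_t^{i+\ell}$ just before period $e-2$ and equals $a_t^i$ at its end. (For $e<2$ the two vectors coincide.) By Lemma~\ref{lem:mart}, the successive conditional means of the pieces add up to $(1+\epsilon)S_{i+\ell}$, with $\epsilon$ negligible. By Azuma's inequality, with overwhelming probability the deviation from this sum is
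\[
O\big(1.1^{j-i}\sqrt{k\ell\,T_iT_j}\big)\le T_j\,k^{O(1)}(1.1/\sqrt b)^{j-i}.
\]
This is a negligible multiple of $T_j$. Iterating over $i$ leads from $\sum_t\Psi(a_t)$ to $|\cT|\Psi(0)=O(T_j)$ and proves the claim.

For the second claim, Lemma~\ref{lem:mart} shows that
\[
\int\Phi(x)f^{a_t(\tau)}(x)\exp\Big(-\sum_{\tau'\le\tau}\epsilon_{\tau'}(x)\Big)\,dx
\]
is a supermartingale, where we integrate over the block. It starts at $\int\Phi$, and the exponential factor is at least $1/2$. A sign of level $j$ affects the density only on words that activate it. By (i), these words have probability at most $b^{-j+o(j)}$ under every choice of signs. In one round the means change by $O(k)$ in total. Thus level $j$ contributes at most $U_j$ martingale increments, each at most $b^{-j+o(j)}$. The squares of these bounds sum, over all levels, to at most $b^{-0.9J}$. Azuma's inequality, with deviation $b^{-J/4}/2$, completes the proof.
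\end{proof}

\begin{lemma}\label{lem:good}
With overwhelming probability, the following hold for all sources and tests. The bias summed over any subinterval of a period is negligible, and the total load in every part is at most $1$.
\end{lemma}
\begin{proof}
Let $\alpha$ have level $j$ and interior $u$. Idle rounds, linear rounds, and rounds of another base produce no bias.

In a replay round, the mean of $\alpha$ placed on $I$ is $b^{-j}\sum_x\alpha(x)f_I^a(x)$, a sum with at most $b^2$ nonzero terms. By (iii), it vanishes unless both ends of $I$ have the residues stated there. In that case $|I|\equiv j_0$, so every active proper subinterval of $I$ has length at most $j-\ell$. Apply Lemma~\ref{lem:avg}(1) to $f_I^\pm$ if a test is activated on $I$, and to $f_I$ otherwise. Since $b^{-j}T_j=k^{O(1)}$, we may replace these functions by their means, with negligible total error. Here we use that the means $a_{\alpha,c}$ of a given type are constant during a period. By orthogonality, what remains is exactly the intended drift.

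For the load, (i) bounds the density of $u$ by a constant times that of its prefix of length $\max\{0,j-\ell\}$. Lemma~\ref{lem:avg}(1) applies to the latter, separately for each type and each position relative to the window. So $\E'Y$ sums over a part to $O(kb^{-j}U_j)=O(k\ell^{30})$. If $|u|\ge\ell/2$, then \eqref{eq:long} gives total load $O(\lambda^2k\ell^{30})=O(\ell^{-2})$.

If $|u|<\ell/2$, it suffices to show that $r(V)=O(\lambda^2kb^{-j})$ in every round. The copies of $\alpha$ in $V$ occupy disjoint intervals. Under the uniform law, a sum $V'$ of $n\le k$ such copies satisfies
\begin{equation}\label{eq:short}
\E\cosh(2\lambda V')-1=O(\lambda^2nb^{-j}).
\end{equation}
This settles all rounds except the replay rounds of base $b$. In those, (iii) makes $V$ a sum of independent terms: one for the copies inside each block, and one for the remaining copies, which see uniform digits.

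The bound \eqref{eq:short} persists for each block. If $J<40\ell$, this is because the block has density $O(1)$, by (i). If $J\ge40\ell$, apply Lemma~\ref{lem:avg}(2) to a multiple of $\cosh(2\lambda V')-1$. This function is at most $\lambda^2e^{o(J)}$, so the additive error is at most $\lambda^2b^{-j}$. Finally, the inequality $e^z\le1+z+2(\cosh z-1)$ gives
\begin{equation}\label{eq:mgf}
\E'\exp\big(w\lambda(V'-\E'V')\big)\le e^{2r(V')}\qquad(|w|\le1)
\end{equation}
for any $V'$. Multiplying over the independent terms gives the required bound on $r(V)$.
\end{proof}

\subsection{Proof of the second part}

We first complete the proof of Proposition~\ref{prop:stage}. Fix a source, and choose at most $\ell^2$ variables $V$ in each round, with predictable weights $|w|\le1$. By \eqref{eq:mgf} and H\"older's inequality, the exponential of $\lambda\ell^{-2}\sum w(V-\E'V)-2\sum r(V)$ is a supermartingale. Hence
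\begin{equation}\label{eq:tail}
\Pr\Big[\lambda\ell^{-2}\sum w(V-\E'V)\ge2\sum r(V)+z\Big]\le e^{-z}.
\end{equation}
From now on we intersect all events with that of Lemma~\ref{lem:good}.

\paragraph{Unrecorded noise.}
Fix a list of $k^{O(1)}$ pairs, each consisting of a test and a part of its level, that covers each round at most $\ell^2$ times. We claim that, with overwhelming probability,
\begin{equation}\label{eq:over}
\sum_{\text{pairs}}\Big|\sum_{\tau\in\text{part}}(\xi-\xi')(\tau)\Big|=O(k^{3/2}\ell^{19}).
\end{equation}
If the partial sums of $\xi$ in a part stay within $\Theta/2$, then no truncation or stopping occurs. The contribution of the pair is then at most
\[
\sum_\tau\E'\big(|\xi|\one[|\xi|>\Theta]\big)\le\frac{\Theta}{\cosh(\lambda\Theta)-1},
\]
which is negligible because $\lambda\Theta=\ell^4$.

Otherwise, cut the part just after the first exit from $[-\Theta/2,\Theta/2]$. Let $M$ be the sum of the absolute values of the total noise in the two pieces. Then $M>\Theta/2$, and the contribution is at most $M+3\Theta\le7M$. Membership in the two pieces is predictable. Apply \eqref{eq:tail} with $z=(k+m)\ell$ to each choice of $m$ pairs and $2m$ signs, for every $m$. There are $k^{O(m)}$ such choices. So, with overwhelming probability, the $m$ pairs that actually exit satisfy
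\[
m\ell^2/2\le\lambda\ell^{-2}\sum M\le2m+(k+m)\ell .
\]
Thus $\sum M=O(k\ell^3/\lambda)$, which proves \eqref{eq:over}. Applying \eqref{eq:over} to one test and one epoch shows that, with overwhelming probability, no $\zeta_\alpha$ is ever clipped.

\paragraph{The outstanding error.}
Fix $(b,\rho)$ and a time $t$. The intended drifts cancel all recorded noise two periods later, and all unrecorded noise and bias two epochs later. Let $w(\tau)$ and $w'(\tau)$ be the fractions of these two cancellations for round $\tau$ that are still pending at time $t$. Then
\begin{equation}\label{eq:account}
\sum_{\tau<t}\sum_pV_{p,\alpha}(\tau)
=\sum_p\sum_{\tau<t}w\,\xi_{p,\alpha}
+\sum_p\sum_{\tau<t}(w'-w)(\xi_{p,\alpha}-\xi'_{p,\alpha})
+\sum_{\tau<t}w'\beta_\alpha .
\end{equation}
For each source and test, the weights are deterministic, lie in $[0,1]$, and are constant on parts. We have $w=1$ if $t-\tau\le T_j$, and $w=0$ if $t-\tau>3T_j$. The same holds for $w'$, with $k^5T_j$ in place of $T_j$.

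Fix $y$ and $s$ as in Lemma~\ref{lem:expand}, and combine the identities \eqref{eq:account} with the coefficients of $G_s$. There are $O(1)$ tests at each level. The bias term is negligible by Lemma~\ref{lem:good}. In the middle term, each round has $w'\ne w$ at only $O(\log k)$ levels. So \eqref{eq:over} bounds that term by $O(k^{3/2}\ell^{19})$ for each $p$.

For the first term, fix $p$ and a round $\tau$, and let $i$ be the least level with $3T_i\ge t-\tau$. If there is no such level, the round contributes nothing. Levels below $i$ have weight 0, and levels above $i+\ell$ have weight 1. Treat the $O(\ell)$ tests with levels in $[i,i+\ell]$ and nonzero weight as separate variables. Combine all higher levels into one variable. By Lemma~\ref{lem:expand}, that variable is $O(Y_{p,\alpha})$ for a test $\alpha$ of level $i+\ell$ with the interior prescribed by $y$. By \eqref{eq:long}, its value of $r$ is at most a constant times the load of $\alpha$.

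Each level $j$ is thus charged only for its load in the last $3T_j$ rounds, which meet $O(K_J)$ parts. Consequently
\[
\sum r=O\Big(\sum_{j\le k}k/j\Big)=O(k\log k).
\]
After rescaling the coefficients by a constant, \eqref{eq:tail} with $z=k\ell$ bounds the first term by $O(k^{3/2}\ell^{19})$ in absolute value. Summing over $p$, we obtain, with overwhelming probability,
\begin{equation}\label{eq:final}
\Big|\sum_{\substack{n\equiv\rho\ (\mathrm{mod}\ \ell)\\ n\text{ in rounds }0,\dots,t-1}}G_s(x_nx_{n+1}\cdots)\Big|=O(k^{3/2}\ell^{22})
\end{equation}
for all $e^{O(k)}$ choices of $b\in\cB$, $\rho$, $t$, $y$, and $s$.

Every base in $[2,B]$ is $b^v$ for some $b\in\cB$ and some $v$ dividing $\ell$. Its points are the $\{b^nx\}$ with $v\mid n$. Sum \eqref{eq:final} over $\rho\equiv s\pmod v$, and then over $s$ with weights $b^{-s}$. Lemma~\ref{lem:expand} gives the discrepancy bound $O(k^{3/2}\ell^{23})$. Shifting the summation ranges by $s$, rounding a general $y$ to $k$ digits, and including incomplete rounds and the two margins cost $O(\Lambda)$ in all. A general interval $I$ is a difference of two initial intervals. This proves Proposition~\ref{prop:stage}.

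To construct $\nu$, apply the proposition repeatedly, doubling $k$ at each stage. Let $B$ tend to infinity so slowly that the proposition applies and $\ell\le2(\log k)^2$. Condition each stage on property 2, which at most doubles its probabilities. By property 1, every dyadic interval of length $2^{-n}$ then has measure at most $2^{-n+o(n)}$. This gives the stated bound on $\nu(I)$.

Fix $b$. The stages with $B<b$ contribute $O_b(1)$ to the discrepancy. If the location $N\log b$ falls in the stage with parameter $k$, then $k=O_b(\log N)$, because the preceding stage has more than $2^{k/2}$ bits. The bounds for the stages up to this one sum to $O(k^{3/2}(\log k)^{48})$. This proves the second part of Theorem~\ref{thm:main}. \qed

\section{Dimension}

Theorem~\ref{thm:main} becomes a sharp threshold when stated in terms of Hausdorff dimension $\dim_{\mathrm H}$ and packing dimension $\dim_{\mathrm P}$; see \cite{Fal} for these notions. Let
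\[
E_b(\eta)=\{x\in[0,1):\Delta_b(x,N)=O((\log N)^\eta)\}.
\]

\begin{theorem}
The numbers $x$ with $\Delta_b(x,N)=o((\log N)^{3/2})$ for some $b$ form a set of packing dimension $0$. Moreover,
\[
\dim_{\mathrm P}\bigcup_{b\ge2}E_b(\eta)=0\quad\text{if }\eta<\tfrac32,
\qquad
\dim_{\mathrm H}\bigcap_{b\ge2}E_b(\eta)=1\quad\text{if }\eta>\tfrac32 .
\]
\end{theorem}
\begin{proof}
Fix $\varepsilon>0$, and take $c=c(b,\varepsilon)$ from Theorem~\ref{thm:main}. For each $b$ and $N_0$, the set of $x$ with $\Delta_b(x,N)\le c(\log N)^{3/2}$ for all $N\ge N_0$ has upper box dimension at most $\varepsilon$. Countably many such sets cover the set in the first assertion, so its packing dimension is at most $\varepsilon$. This also settles $\eta<3/2$. For $\eta>3/2$ the intersection has $\nu$-measure 1, and the mass distribution principle gives dimension 1.
\end{proof}

The threshold also has a gambling form. A \emph{martingale} is a function $d:\Sigma^*\to[0,\infty)$ with initial capital 1 and $d(w)=b^{-1}\sum_{a\in\Sigma}d(wa)$. Its capital after $N$ digits is at most $b^N$. We write $x{\upharpoonright}N$ for the first $N$ base-$b$ digits of $x$.

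\begin{theorem}
Fix $b\ge2$.
\begin{enumerate}
\item There is a computable martingale $d$ such that $d(x{\upharpoonright}N)\ge b^{N-o(N)}$ whenever $\Delta_b(x,N)=o((\log N)^{3/2})$.
\item Every martingale $d$ satisfies $d(x{\upharpoonright}N)\le b^{o(N)}$ for $\nu$-almost every $x$.
\end{enumerate}
\end{theorem}
\begin{proof}
For positive integers $N$ and $m$, consider the strings of length $N$ that begin some $x$ with $\Delta_b(x,N)\le m$. This set is computable from $(N,m)$, since it is defined in the first-order theory of the real field. Let $\pi_{N,m}$ be the measure that chooses one of these strings uniformly and continues it with uniform digits. If the set is empty, let $\pi_{N,m}$ be uniform. Put
\[
d(w)=b^{|w|}\sum_{N,m\ge1}\frac{\pi_{N,m}(w)}{N(N+1)m(m+1)}.
\]
This is a computable martingale. The term with $m=\lceil\Delta_b(x,N)\rceil$ gives the first claim, by part 1 of Theorem~\ref{thm:main}.

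For the second claim, a martingale reaches $b^{\varepsilon N}$ on at most $b^{(1-\varepsilon)N}$ strings of length $N$. These strings have total $\nu$-measure at most $b^{-\varepsilon N+o(N)}$, and the Borel--Cantelli lemma applies.
\end{proof}

\end{document}
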